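\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{exa}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ab}{\mathcal{A}}
\newcommand{\Kf}{\mathcal{K}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimC}{\dim_{\mathrm C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Conformal dimension of the Mandelbrot boundary]{The boundary of the Mandelbrot set has conformal dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}


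\begin{abstract}
We show that no quasisymmetric map into a metric space lowers the Hausdorff dimension of the boundary of the Mandelbrot set. The same holds for the Julia set of a generic parameter on this boundary, and for the bifurcation locus of every holomorphic one-parameter family of rational maps.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether a quasisymmetric change of metric can lower the dimension of the boundary of the Mandelbrot set. An embedding $f\colon X\to Y$ of metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ with
\[
 \frac{d_Y(f(x),f(y))}{d_Y(f(x),f(z))}\le\eta\left(\frac{d_X(x,y)}{d_X(x,z)}\right)
\]
whenever $x\ne z$. The \emph{conformal dimension} $\dimC X$, which goes back to Pansu \cite{Pan}, is the infimum of the Hausdorff dimensions $\dimH f(X)$ over all such $f$ and $Y$. The space is \emph{minimal} if $\dimC X=\dimH X$. See \cite{MT} for background.

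For an integer $d\ge2$ we write $P_c(z)=z^d+c$ and denote the Julia set of $P_c$ by $J_c$. The set $M_d$ consists of those $c\in\C$ for which the orbit of $0$ under $P_c$ is bounded, and $M=M_2$ is the \emph{Mandelbrot set}. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

Shishikura \cite{Shi98} proved that $\dimH\partial M=2$. As $\partial M$ is a planar continuum, we have $1\le\dimC\partial M\le2$. To our knowledge, nothing beyond these trivial bounds has been known. Our main result determines the value.

\begin{thm}\label{thm:main}
Let $d\ge2$ and let $U\subset\C$ be an open set that meets $\partial M_d$. Then
\[
 \dimC(U\cap\partial M_d)=2.
\]
In particular, the boundary of the Mandelbrot set is minimal.
\end{thm}

The proof, which is given in Section \ref{sec:proof}, also applies in the dynamical plane.

\begin{thm}\label{thm:julia}
For a generic $c\in\partial M_d$ we have $\dimC J_c=2$. For a generic $\alpha\in\R/\Z$, the Julia set of $z\mapsto e^{2\pi i\alpha}z+z^2$ has conformal dimension $2$.
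\end{thm}

The word generic cannot be dropped, see Example \ref{ex:john}. Allowing all degrees $d$ in Theorem \ref{thm:main} leads to the following statement.

\begin{cor}\label{cor:bif}
The bifurcation locus of a holomorphic family of rational maps over the unit disc is either empty or has conformal dimension $2$.
\end{cor}

For Hausdorff dimension, these statements are due to Shishikura \cite[Theorems A, B and C]{Shi98} and McMullen \cite{McU}. A quasiconformal homeomorphism of the plane preserves the class of sets of dimension two \cite{GV}, but general quasisymmetric maps do not. Romney \cite{Rom} showed that they can send a subset of the square of full area to a set of arbitrarily small dimension. Moreover, the Cantor repellers that carry the dimension in \cite{Shi98} have conformal dimension zero. The earlier result on connected polynomial Julia sets that is closest to ours points the other way. Kinneberg \cite{Kin} proved that the conformal dimension is one when the basin of infinity is a John domain.

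Lower bounds for conformal dimension usually come from a large family of curves \cite{Tys}, or of sets of conformal dimension one \cite{Hak,BHL}. We know of no such family in $\partial M$. Instead we use an argument that resembles one of Ojala, Rajala and Suomala \cite{ORS}. They cut out of a uniformly perfect space a sequence of closed balls whose diameters lie in $\ell^p$ for all $p>0$, and show that the remaining set is null either for all doubling measures or for none. A doubling measure obeys upper and lower power bounds with unknown exponents. These bounds reduce their problem to a comparison of two powers of a large number. The parameter $p$ is chosen \emph{after} the measure, and so decides the comparison whatever the exponents are.

We work with a quasisymmetric map $f$ rather than a measure. Here too there are two power bounds, with unknown exponents $\beta$ and $1/\beta$. Near a parabolic parameter with $q$ petals we find Cantor sets that split, at each step, into an $R\times R$ array of pieces. The pieces are too small to fill the array, but only by a factor of about $R^{1/q}$. When we estimate the $s$-dimensional measure of the image, $s<2$, we gain a power of $R$ with exponent comparable to $(2-s)/\beta$, and the gaps cost a power with exponent comparable to $\beta/q$. Parabolic parameters with large $q$ are dense in $\partial M_d$, so $q$ can be chosen after $f$.

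The Cantor sets come from parabolic implosion. The lattice that produces them is the one behind the dimension estimates in \cite{Shi98} and behind McMullen's bound $2q/(q+1)$ in \cite{McII}. We construct them in full, since we need their shape and not only their dimension. To move them to the parameter plane we use the holomorphic motion from \cite[Lemma 3.2]{Shi98}.

Section \ref{sec:prel} collects what we need about quasisymmetric maps and parabolic points. In Section \ref{sec:grid} we prove a criterion for a space to have conformal dimension at least two, and in Section \ref{sec:proof} we verify it for the sets above. The last section contains two examples and some questions.

\section{Preliminaries}\label{sec:prel}

We write $D(z,r)$ for an open disc. If $D$ is a disc, then $\frac12D$ is the concentric disc of half the radius. The notation $x\asymp y$ means that $x/y$ lies between two positive constants, whose dependence will be specified.

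If $f$ is $\eta$-quasisymmetric and $E\subset E'$ are bounded sets of positive diameter, then by \cite[Proposition 10.8]{Hei}
\begin{equation}\label{eq:diam}
 \frac{1}{2\eta(\diam E'/\diam E)}\le\frac{\diam f(E)}{\diam f(E')}\le\eta\left(\frac{2\diam E}{\diam E'}\right).
\end{equation}
For $A,\beta\ge1$, we call $f$ an \emph{$(A,\beta)$-map} if it is quasisymmetric with
\[
 \eta(t)=A\max\{t^\beta,t^{1/\beta}\}.
\]
An $(A,\beta)$-map composed with an $(A',\beta')$-map is an $(A'',\beta\beta')$-map, where $A''$ depends only on these four numbers.

A space $X$ with more than one point is \emph{uniformly perfect} if there is $C>1$ such that, for all $x\in X$ and $0<r<\diam X$, some point of $X$ has distance between $r/C$ and $r$ from $x$. Every quasisymmetric embedding of such a space is an $(A,\beta)$-map for some $A$ and $\beta$, see \cite[Theorem 11.3]{Hei}.

We use two classical distortion results. By Koebe's theorem, a univalent function $g$ on a disc $D$ centered at $z$ satisfies
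\begin{equation}\label{eq:koebe}
 |g(x)-g(y)|\asymp|g'(z)||x-y|\qquad\text{for }x,y\in\tfrac12D,
\end{equation}
with absolute constants. Next, suppose that $h_t\colon E\to\C$, $|t|<2$, is a \emph{holomorphic motion} of $E\subset\C$. This means that each $h_t$ is injective, $h_0$ is the identity, and $t\mapsto h_t(z)$ is holomorphic for each $z$. Then $h_1$ extends to a $3$-quasiconformal map of $\C$, and so it is an $(A,3)$-map with an absolute constant $A$. See \cite[Theorem 12.3.2 and Corollary 3.10.4]{AIM}.

We turn to dynamics, for which our general reference is \cite{Mil}. Fix $d\ge2$. The set $M_d$ is compact and connected and has connected complement \cite{EMS}, so $\partial M_d$ is a continuum. If $c\in M_d$, then $J_c$ is connected and the filled Julia set lies in $\overline D(0,2)$. If $c\notin M_d$, then all cycles of $P_c$ are repelling.

Let $q\ge2$. Suppose that $P_{c_0}$ has a periodic point $\zeta$, of period $m$, whose multiplier $\lambda_0$ is a primitive $q$th root of unity. For $c$ near $c_0$ this point moves holomorphically, and we denote its multiplier by $\lambda(c)$. We call $c_0$ a \emph{$q$-parameter} if, in addition, $\lambda'(c_0)\ne0$.

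\begin{lem}\label{le:dense}
Every disc $U$ that meets $\partial M_d$ contains $q$-parameters with arbitrarily large $q$.
\end{lem}

\begin{proof}
By Montel's theorem, $U$ contains a parameter for which $0$ is periodic, say with period $m$. Let $W\subset M_d$ be the open set of parameters with an attracting cycle of period $m$. The disc $U$ meets both $W$ and $\C\setminus M_d$. Hence $U\cap\partial W$ separates $U$ and is infinite.

The parameters for which $P_c^m$ has a fixed point of multiplier $1$ form an algebraic subset of $M_d$, which must be finite. Pick $c_1\in U\cap\partial W$ outside this set. Near $c_1$, all fixed points of $P_c^m$ move holomorphically and keep their periods. One of them has period $m$ and a multiplier $\lambda(c)$ such that $|\lambda(c_1)|=1$ and $|\lambda(c)|<1$ for some $c$ arbitrarily close to $c_1$. Thus $\lambda$ is not constant. On a small disc around $c_1$ it has finitely many critical values, and its image contains an arc of the unit circle. This arc contains roots of unity of arbitrarily large order that are not critical values.
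\end{proof}

Let $c_0$ be a $q$-parameter. Put $F=P_{c_0}^{mq}$ and $J=J_{c_0}$, and let $\Kf$ be the filled Julia set. There is only one critical point, so $\zeta$ has exactly $q$ attracting directions. They are permuted cyclically by $P_{c_0}^m$, and the critical point lies in the basin of the cycle. In particular, $F$ has no critical points on $J$.

We recall the Fatou coordinates, see \cite[Section 10]{Mil} and \cite[Sections 4 and 7]{Shi98}. Fix a repelling direction at $\zeta$. Its Fatou parametrization is a non-constant entire function $\Psi$ with
\begin{equation}\label{eq:psi}
 \Psi(u+1)=F(\Psi(u))\qquad\text{and}\qquad(-u)^{1/q}\,(\Psi(u)-\zeta)\to\gamma\ne0.
\end{equation}
The limit is taken as $u\to\infty$ in any closed subsector of the left half-plane. The function $\Psi$ maps some upper half-plane into the basin $\Ab$, under $F$, of one of the adjacent attracting directions. The set $\Ab$ is open and bounded, $\partial\Ab\subset J$, and $\Ab$ contains a point $z_*$ of the critical orbit.

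The attracting Fatou coordinate $\Phi\colon\Ab\to\C$ is holomorphic and satisfies $\Phi\circ F=\Phi+1$. The function $\Phi(\Psi(u))-u$ has period $1$, and it has a finite limit as $\Im u\to+\infty$. We add a constant to $\Phi$ so that
\begin{equation}\label{eq:horn}
 \Phi(\Psi(u))-u\to0\qquad\text{as }\Im u\to+\infty.
\end{equation}
The \emph{Lavaurs map} with phase $\sigma\in\C$ is
\[
 L_\sigma\colon\Ab\to\C,\qquad L_\sigma(z)=\Psi(\Phi(z)+\sigma).
\]

\begin{thm}[Lavaurs, Shishikura]\label{thm:lavaurs}
There are constants $\theta_+\in\R$ and $\theta_-\in\C$, and positive integers $k_n^\pm$, with the following property. Let $c_n^\pm(\sigma)$ be the parameter near $c_0$ determined by
\begin{equation}\label{eq:cn}
 \lambda\bigl(c_n^\pm(\sigma)\bigr)=\lambda_0\exp\left(\frac{\pm2\pi i}{q^2(n+\theta_\pm-\sigma)}\right).
\end{equation}
Then, for each choice of sign,
\[
 P_{c_n^\pm(\sigma)}^{k_n^\pm}(z)\to L_\sigma(z)\qquad\text{as }n\to\infty,
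\]
locally uniformly in $(\sigma,z)\in\C\times\Ab$.
\end{thm}

This is the basic theorem of parabolic implosion, applied to the germs of $P_c^m$. See \cite{Lav,Dou} for one petal, and \cite[Sections 4 and 7, and the Appendix]{Shi98} for $q$ petals. The account in \cite[Section 2]{Kap} is convenient for checking that \eqref{eq:horn} makes $\theta_+$ real. There the rotation number is $p/q+q^{-2}(1/\alpha+r)^{-1}$ with a rational constant $r$, the phase is the limit of $n-1/\alpha$, and the limit in \eqref{eq:horn} is an integer. One passes from one pair of petals to another by composing with iterates of $P_c^m$. The statement for the minus sign follows from that for the plus sign by complex conjugation and a change of petal.

On any fixed disc, $c_n^\pm$ is defined and univalent for large $n$, and $c_n^\pm\to c_0$ uniformly.

By a \emph{limit map} $H_\sigma$ we mean a finite composition of the maps $P_{c_0}$ and $L_\sigma$. It is holomorphic in $(\sigma,z)$ on an open subset of $\C^2$. Replace each $P_{c_0}$ by $P_{c_n^\pm(\sigma)}$, and each $L_\sigma$ by the iterate in Theorem \ref{thm:lavaurs}. This gives integers $N_n$, independent of $\sigma$, such that
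\begin{equation}\label{eq:approx}
 P_{c_n^\pm(\sigma)}^{N_n}(z)\to H_\sigma(z)
\end{equation}
locally uniformly on that open set.

\section{A sufficient condition for minimality}\label{sec:grid}

In this section we show that a space has conformal dimension at least two if it contains Cantor sets whose pieces almost fill a square array. The order in which the parameters are chosen resembles that of the proof of \cite[Theorem 1.1]{ORS}. The ingredients are standard: a discrete length--area estimate, and a measure built from the diameters of the images, as in \cite{BT,Hak}.

For an integer $R\ge2$ let $I=\{1,\dots,R\}^2\subset\R^2$, and let $I^*$ be the set of finite words in the alphabet $I$.

\begin{defin}\label{def:grid}
Let $K\ge1$. A set $\Lambda\subset\C$ is an \emph{$(R,K)$-grid set} if there are compact sets $\Lambda_w$, $w\in I^*$, of positive diameter, with $\Lambda_\emptyset=\Lambda$ and $\Lambda_w=\bigcup_{a\in I}\Lambda_{wa}$, such that the following hold for all $w\in I^*$.
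\begin{enumerate}[(i)]
\item If $a,b\in I$ are distinct, $x\in\Lambda_{wa}$ and $y\in\Lambda_{wb}$, then
\[
 \frac{|a-b|}{KR}\le\frac{|x-y|}{\diam\Lambda_w}\le\frac{K|a-b|}{R}.
\]
\item For all $a\in I$ we have $\diam\Lambda_{wa}\ge(KR)^{-1}\diam\Lambda_w$.
\end{enumerate}
\end{defin}

An $(R,K)$-grid set is also an $(R,K')$-grid set for every $K'\ge K$.

\begin{thm}\label{thm:criterion}
Let $X$ be a uniformly perfect metric space and let $A_0,\beta_0\ge1$. Suppose that for every $j\in\N$ there is $R\ge j$ such that some $(R,R^{1/j})$-grid set embeds into $X$ by an $(A_0,\beta_0)$-map. Then $\dimC X\ge2$.
\end{thm}

\begin{proof}
Fix a quasisymmetric embedding of $X$ and a number $0<s<2$. Since $X$ is uniformly perfect, the composition of this embedding with any of the given ones is an $(A,\beta)$-map, where $A$ and $\beta$ do not depend on $j$. Put
\[
 \delta=\frac{2-s}{24\beta^2}.
\]
Taking $j$ large, we see that it is enough to prove the following. If $R$ is large in terms of $A$, $\beta$ and $s$, and $f$ is an $(A,\beta)$-map on an $(R,K)$-grid set $\Lambda$ with $K=R^\delta$, then $\dimH f(\Lambda)\ge s$. We may assume that $4K\le R$.

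Write $\rho_w=\diam f(\Lambda_w)$ and fix $w\in I^*$. If $|a-b|=1$, then (i) gives
\begin{equation}\label{eq:pair}
 \diam(\Lambda_{wa}\cup\Lambda_{wb})\le\frac{2K}{R}\diam\Lambda_w.
\end{equation}
Every letter has a neighbor, so \eqref{eq:diam} yields
\begin{equation}\label{eq:gain}
 \rho_{wa}\le A(4K/R)^{1/\beta}\rho_w\qquad\text{for all }a\in I.
\end{equation}

Fix a row index $l$, and let $E_k=\Lambda_{w(k,l)}\cup\Lambda_{w(k+1,l)}$ for $1\le k<R$. By \eqref{eq:pair} and (ii), $\diam E_k\le2K^2\diam\Lambda_{w(k,l)}$. Hence
\[
 \diam f(E_k)\le2\eta(2K^2)\rho_{w(k,l)}.
\]
By (i), the set $E=\bigcup_kE_k$ has diameter at least $(2K)^{-1}\diam\Lambda_w$. Consecutive sets $E_k$ intersect, and therefore
\[
 \rho_w\le2\eta(2K)\diam f(E)\le\kappa\sum_{k=1}^R\rho_{w(k,l)},
\]
where $\kappa=4\eta(2K)\eta(2K^2)=4^{1+\beta}A^2K^{3\beta}$. We sum over the $R$ rows and apply the Cauchy--Schwarz inequality to obtain
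\begin{equation}\label{eq:loss}
 \sum_{a\in I}\rho_{wa}^2\ge\frac1{R^2}\Bigl(\sum_{a\in I}\rho_{wa}\Bigr)^2\ge\kappa^{-2}\rho_w^2.
\end{equation}

By \eqref{eq:gain} and \eqref{eq:loss}, there is $\varepsilon=\varepsilon(A,\beta,s)>0$ such that
\[
 \sum_{a\in I}\rho_{wa}^s\ge\varepsilon R^{(1-\delta)(2-s)/\beta-6\beta\delta}\rho_w^s\ge\varepsilon R^{(2-s)/(4\beta)}\rho_w^s.
\]
Thus, once $R$ is large,
\begin{equation}\label{eq:sub}
 \sum_{a\in I}\rho_{wa}^s\ge\rho_w^s\qquad\text{for all }w\in I^*.
\end{equation}

The sets $\Lambda_{wa}$, $a\in I$, are disjoint, and by \eqref{eq:pair} the diameters decrease geometrically with the length of the word. Hence there is a probability measure $\mu$ on $\Lambda$ with
\[
 \mu(\Lambda_{wa})=\frac{\rho_{wa}^s}{\sum_{b\in I}\rho_{wb}^s}\,\mu(\Lambda_w).
\]
Induction and \eqref{eq:sub} give $\mu(\Lambda_w)\le(\rho_w/\rho_\emptyset)^s$. In particular $\mu$ has no atoms.

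Let $S\subset\Lambda$ contain at least two points, and let $w$ be the longest word with $S\subset\Lambda_w$. By (i), $\diam S\ge(KR)^{-1}\diam\Lambda_w$. So $\rho_w\le2\eta(KR)\diam f(S)$, and
\[
 \mu(S)\le\left(\frac{2\eta(KR)}{\rho_\emptyset}\right)^s(\diam f(S))^s.
\]
The mass distribution principle now shows that $\dimH f(\Lambda)\ge s$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof rests on five lemmas. In all of them $c_0$ is a fixed $q$-parameter, and we use the notation of Section \ref{sec:prel}. Constants may depend on $c_0$, and hence on $q$, but never on $R$ or $n$. The first lemma lets us return to the parabolic point with a non-zero derivative.

\begin{lem}\label{le:hit}
Let $g$ be a non-constant holomorphic function on a domain, and suppose that its image meets $J$. Then there are a point $u$ of the domain and an integer $l\ge0$ such that $F^l(g(u))=\zeta$ and $(F^l\circ g)'(u)\ne0$.
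\end{lem}

\begin{proof}
The map $g$ is open and $J$ has no isolated points, so $g^{-1}(J)$ has none. Hence there is a disc that meets $g^{-1}(J)$ and on which $g'\ne0$. The image of this disc contains an iterated $F$-preimage of $\zeta$, because these preimages are dense in $J$. Finally, $F'\ne0$ on $J$.
\end{proof}

Next we select the phase. It has to lie in the lower half-plane, since only then will the lattice $\Z+\sigma\Z$ be available to us.

\begin{lem}\label{le:phase}
We have $\Im\theta_-<0$. Moreover, there are $\sigma_0$ with $\Im\sigma_0<0$ and $l\ge0$ such that the function $V(\sigma)=F^l(L_\sigma(z_*))$ satisfies $V(\sigma_0)=\zeta$ and $V'(\sigma_0)\ne0$.
\end{lem}

\begin{proof}
The function $g(\sigma)=L_\sigma(z_*)$ is entire and not constant. Therefore the open set $O=\{\sigma:g(\sigma)\notin\Kf\}$ is non-empty. If $\sigma\in O$, then some limit map sends the critical point outside $\overline D(0,2)$. By \eqref{eq:approx}, $c_n^\pm(\sigma)\notin M_d$ for large $n$, and so $|\lambda(c_n^\pm(\sigma))|>1$. On the other hand, \eqref{eq:cn} gives
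\[
 \log|\lambda(c_n^\pm(\sigma))|=\mp\frac{2\pi\Im(\sigma-\theta_\pm)}{q^2|n+\theta_\pm-\sigma|^2}.
\]
Since $\theta_+$ is real, we conclude that
\[
 O\subset\{\sigma:\Im\theta_-<\Im\sigma<0\}.
\]
This proves the first claim. It also shows that the image of the lower half-plane under $g$ meets both $\Kf$ and its complement. This image is connected, so it meets $J$, and Lemma \ref{le:hit} applies.
\end{proof}

The third lemma provides a coordinate in which $F$ and $L_\sigma$ are both translations. Let $Q=\{v:\Re v<0<\Im v\}$.

\begin{lem}\label{le:lattice}
Let $\Im\sigma_0<0$. There are a disc $\Delta$ centered at $\sigma_0$, with closure in the lower half-plane, a half-plane $\Pi=\{u:\Im u>h\}$, and maps $\Theta_\sigma\colon\Pi\to\Ab$, holomorphic in $(\sigma,u)\in\Delta\times\Pi$, with the following properties.
\begin{enumerate}[(a)]
\item $\Theta_\sigma(u+1)=F(\Theta_\sigma(u))$ if $u\in\Pi$, and $\Theta_\sigma(u+\sigma)=L_\sigma(\Theta_\sigma(u))$ if $u+\sigma\in\Pi$.
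\item $R^{1/q}(\Theta_\sigma(Rv)-\zeta)\to\gamma(-v)^{-1/q}$ as $R\to\infty$, uniformly for $\sigma\in\Delta$ and $v$ in a compact subset of $Q$.
\item There are a limit map $H_\sigma$ and a point $u_0\in\Pi$ such that $H_{\sigma_0}\circ\Theta_{\sigma_0}$ is defined near $u_0$, sends $u_0$ to $\zeta$, and has non-zero derivative at $u_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $G_\sigma(u)=\Phi(\Psi(u))+\sigma$ is defined on an upper half-plane and commutes with $u\mapsto u+1$. By \eqref{eq:horn}, in the coordinate $e^{2\pi iu}$ it becomes a germ that fixes $0$ with multiplier $e^{2\pi i\sigma}$. This multiplier has modulus greater than $1$ when $\Im\sigma<0$.

Koenigs' linearization, which depends holomorphically on parameters \cite[Section 8]{Mil}, therefore gives $\Delta$, $\Pi$ and a holomorphic family of maps $\chi_\sigma$ on $\Pi$ such that
\[
 \chi_\sigma(u+1)=\chi_\sigma(u)+1,\qquad\chi_\sigma(u+\sigma)=G_\sigma(\chi_\sigma(u))\quad\text{for }u+\sigma\in\Pi,
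\]
and $\chi_\sigma(u)-u\to0$ uniformly as $\Im u\to+\infty$. We take $h$ so large that $\Theta_\sigma=\Psi\circ\chi_\sigma$ has values in $\Ab$. Now (a) follows from \eqref{eq:psi} and the identity $L_\sigma\circ\Psi=\Psi\circ G_\sigma$. Property (b) follows from the limit in \eqref{eq:psi}.

To prove (c), write $L=L_{\sigma_0}$ and $\Theta=\Theta_{\sigma_0}$. Suppose that $L^k(\Theta(\Pi))\subset\Ab$ for all $k\ge0$. By (a), the formula $\Theta(u+k\sigma_0)=L^k(\Theta(u))$ would then extend $\Theta$ to an entire function with values in the bounded set $\Ab$. This is impossible, since $\Theta$ is not constant by (b).

Let $k\ge1$ be the least integer with $L^k(\Theta(\Pi))\not\subset\Ab$. Then $g=L^k\circ\Theta$ is holomorphic on $\Pi$. When $\Im u$ is large we have $g(u)=\Theta(u+k\sigma_0)\in\Ab$. So $g$ is not constant, and the connected set $g(\Pi)$ meets $\partial\Ab\subset J$. Lemma \ref{le:hit} gives (c) with $H_\sigma=F^l\circ L_\sigma^k$.
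\end{proof}

We now use an $R\times R$ block of lattice points to build grid sets in nearby Julia sets.

\begin{lem}\label{le:grid}
Let $\Im\sigma_0<0$, and let $c_n$ stand for $c_n^+$ or for $c_n^-$. There are a disc $\Delta'$ centered at $\sigma_0$ and a constant $C$ such that, for all large $R$ and all $n\ge n_0(R)$, there are holomorphic functions
\[
 z_\omega\colon\Delta'\to D(\zeta,CR^{-1/q}),\qquad\omega\in I^{\N},
\]
with the following properties.
\begin{enumerate}[(a)]
\item For each $\sigma\in\Delta'$, the points $z_\omega(\sigma)$ are distinct and form an $(R,CR^{1/q})$-grid set $\Lambda^\sigma\subset J_{c_n(\sigma)}$.
\item For each $\omega$ and each $j\in\N$ there is an integer $N_j$ such that
\[
 \bigl|(P^{N_j}_{c_n(\sigma)})'(z_\omega(\sigma))\bigr|\ge2^j\qquad\text{for all }\sigma\in\Delta'.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{le:lattice}. There is $\varepsilon>0$ such that
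\begin{equation}\label{eq:lat}
 \varepsilon|a|\le|a_1+a_2\sigma|\le|a|/\varepsilon\qquad\text{for }a=(a_1,a_2)\in\Z^2,\ \sigma\in\Delta.
\end{equation}
We apply the implicit function theorem to Lemma \ref{le:lattice}(c). After shrinking $\Delta$, we get a disc $B$ centered at $\zeta$ and maps
\[
 S_\sigma\colon B\to\Pi\cap D(u_0,\varepsilon/4),
\]
holomorphic in $(\sigma,z)\in\Delta\times B$, such that
\[
 H_\sigma\circ\Theta_\sigma\circ S_\sigma=\mathrm{id}\qquad\text{and}\qquad|S_\sigma(z)-S_\sigma(z')|\asymp|z-z'|.
\]

Fix an integer $T\ge1+2\sup_{\sigma\in\Delta}|\sigma|$. For $a\in I$, $\sigma\in\Delta$ and $z\in B$, put
\[
 \tau_a=(TR+a_1)+(R+a_2)\sigma,\qquad\varphi_{a,\sigma}(z)=\Theta_\sigma\bigl(S_\sigma(z)-\tau_a\bigr).
\]
Subtracting $1$ or $\sigma$ from a point of $\Pi$ leaves it in $\Pi$. So $\varphi_{a,\sigma}$ is well defined, and Lemma \ref{le:lattice}(a) shows that
\begin{equation}\label{eq:inverse}
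 H_\sigma\circ L_\sigma^{R+a_2}\circ F^{TR+a_1}\circ\varphi_{a,\sigma}=\mathrm{id}\qquad\text{on }B.
\end{equation}

For large $R$, all the points $(S_\sigma(z)-\tau_a)/R$ lie in a compact set $Q_0\subset Q$ that does not depend on $R$. The limit function in Lemma \ref{le:lattice}(b) is univalent on $Q$, and the difference quotients converge to those of the limit uniformly on $Q_0\times Q_0$. Hence, for large $R$,
\[
 |\Theta_\sigma(u)-\Theta_\sigma(u')|\asymp R^{-1-1/q}|u-u'|\qquad\text{for }u,u'\in RQ_0.
\]
Together with \eqref{eq:lat} and Lemma \ref{le:lattice}(b), this gives a constant $C$ such that, for $z,z'\in B$ and distinct $a,b\in I$,
\begin{equation}\label{eq:ifs}
\begin{split}
 |\varphi_{a,\sigma}(z)-\zeta|&\le\tfrac12CR^{-1/q},\\
 |\varphi_{a,\sigma}(z)-\varphi_{a,\sigma}(z')|&\asymp R^{-1-1/q}|z-z'|,\\
 |\varphi_{a,\sigma}(z)-\varphi_{b,\sigma}(z')|&\asymp R^{-1-1/q}|a-b|.
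\end{split}
\end{equation}
All the constants are independent of $R$ and $\sigma$.

Now fix a large $R$, and let $\Delta'=\frac12\Delta$ and $B'=\frac12B$. By \eqref{eq:inverse} and \eqref{eq:approx}, there are integers $N(a,n)$ such that
\[
 P_{c_n(\sigma)}^{N(a,n)}\circ\varphi_{a,\sigma}\to\mathrm{id}
\]
locally uniformly on $\Delta\times B$. For large $n$ and $\sigma\in\Delta'$, this composition therefore has a $2$-bi-Lipschitz inverse branch $\iota_{a,\sigma}\colon B'\to B$, which is holomorphic in $(\sigma,z)$. The maps $\psi_{a,\sigma}=\varphi_{a,\sigma}\circ\iota_{a,\sigma}$ are inverse branches of $P_{c_n(\sigma)}^{N(a,n)}$ on $B'$. They satisfy \eqref{eq:ifs}, with the constants in the second line changed by a factor of $2$.

As $R$ is large, the maps $\psi_{a,\sigma}$ send $B'$ into a compact subset of $\frac12B'$, have disjoint images, and have Lipschitz constant at most $\frac12$. For $w=w_1\dots w_j\in I^*$ write $\psi_{w,\sigma}=\psi_{w_1,\sigma}\circ\dots\circ\psi_{w_j,\sigma}$, and define
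\[
 z_\omega(\sigma)=\lim_{j\to\infty}\psi_{\omega_1\dots\omega_j,\sigma}(\zeta).
\]
The convergence is uniform, so $z_\omega$ is holomorphic. Different sequences $\omega$ give different points.

With $N_j=N(\omega_1,n)+\dots+N(\omega_j,n)$, the iterate $P_{c_n(\sigma)}^{N_j}$ sends $z_\omega(\sigma)$ into $B'$, with derivative of modulus at least $2^j$. This proves (b). It also shows that the iterates are not normal near $z_\omega(\sigma)$, so that $\Lambda^\sigma\subset J_{c_n(\sigma)}$.

It remains to check Definition \ref{def:grid} for $\Lambda=\Lambda^\sigma$ and $\Lambda_w=\psi_{w,\sigma}(\Lambda)$. The first and third lines of \eqref{eq:ifs} give $\diam\Lambda\asymp R^{-1/q}$. Hence, for $x\in\Lambda_a$ and $y\in\Lambda_b$ with $a\ne b$,
\[
 \frac{|x-y|}{\diam\Lambda}\asymp\frac{|a-b|}{R}\qquad\text{and}\qquad\frac{\diam\Lambda_a}{\diam\Lambda}\asymp R^{-1-1/q}.
\]
Each $\psi_{w,\sigma}$ is univalent on $B'$, and $\Lambda\subset\frac12B'$. By \eqref{eq:koebe}, the same estimates hold inside every $\Lambda_w$, up to absolute factors. Thus (i) and (ii) hold with $K=CR^{1/q}$, once $C$ is enlarged.
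\end{proof}

The last lemma copies a grid set into the parameter plane. What matters is that the distortion of the copy does not depend on $q$.

\begin{lem}\label{le:transfer}
There is an absolute constant $A_0$ with the following property. Let $\sigma_0$ be as in Lemma \ref{le:phase}, let $c_n=c_n^+$, and let $\Delta'$ and $C$ be as in Lemma \ref{le:grid}. For all large $R$ and all $n\ge n_1(R)$, some $(R,CR^{1/q})$-grid set embeds into $c_n(\Delta')\cap\partial M_d$ by an $(A_0,3)$-map.
\end{lem}

\begin{proof}
The function $V$ of Lemma \ref{le:phase} is the value of a limit map at the critical point. By \eqref{eq:approx}, there are integers $l_n$ such that
\[
 V_n(\sigma)=P_{c_n(\sigma)}^{l_n}(0)\to V(\sigma)
\]
uniformly on $\Delta'$. Recall that $V(\sigma_0)=\zeta$ and $V'(\sigma_0)\ne0$. Hence there is $r>0$ such that, for all large $n$, there is a univalent map $y_n\colon D(0,r)\to\Delta'$ with $V_n(y_n(x))=\zeta+x$.

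Take $R$ so large that Lemma \ref{le:grid} applies and $CR^{-1/q}\le r/8$, and then take $n$ large. On $D(0,r)$ define
\[
 \Gamma=c_n\circ y_n\qquad\text{and}\qquad Z_\omega=z_\omega\circ y_n-\zeta.
\]
Then $\Gamma$ is univalent and $|Z_\omega|<r/8$. For $c=\Gamma(x)$, the point $\zeta+x$ lies on the critical orbit of $P_c$, and the point $\zeta+Z_\omega(x)$ lies in $J_c$.

Let $|t|<2$. By Rouch\'e's theorem, the equation
\[
 x=Z_\omega(tx)
\]
has exactly one solution $\xi_\omega(t)$ in $D(0,r/4)$. The solution is simple, so it depends holomorphically on $t$. If $\xi_\omega(t)=\xi_{\omega'}(t)=x$, then $Z_\omega(tx)=Z_{\omega'}(tx)$, and $\omega=\omega'$ by Lemma \ref{le:grid}(a). Thus $Z_\omega(0)\mapsto\xi_\omega(t)$ is a holomorphic motion of the set $\{Z_\omega(0):\omega\in I^{\N}\}$, which is a translate of the grid set $\Lambda^{y_n(0)}$. By the distortion bound for holomorphic motions and by \eqref{eq:koebe},
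\[
 Z_\omega(0)\mapsto\Gamma(\xi_\omega(1))
\]
is an $(A_0,3)$-map with an absolute constant $A_0$.

Fix $\omega$ and put $\xi=\xi_\omega(1)$. We claim that $\Gamma(\xi)\in\partial M_d$. Since $\xi=Z_\omega(\xi)$, the critical orbit for this parameter enters the Julia set, so $\Gamma(\xi)\in M_d$. Suppose that $\Gamma(x)\in M_d$ for all $x$ in a neighborhood of $\xi$. With $N_j$ as in Lemma \ref{le:grid}(b), the functions
\[
 g_j(x)=P_{\Gamma(x)}^{N_j}(\zeta+x)-P_{\Gamma(x)}^{N_j}(\zeta+Z_\omega(x))
\]
are then bounded by $4$ in this neighborhood. The two arguments agree at $x=\xi$, and therefore
\[
 |g_j'(\xi)|=\bigl|(P_{\Gamma(\xi)}^{N_j})'(\zeta+\xi)\bigr|\,|1-Z_\omega'(\xi)|\ge2^j|1-Z_\omega'(\xi)|.
\]
The last factor is not zero, as $\xi$ is a simple solution. For large $j$ this contradicts Cauchy's estimate, and the claim follows.
\end{proof}

The results stated in the introduction now follow.

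\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is clear. For the lower bound, choose a disc $D$ of radius $2r$, centered at a point of $\partial M_d$, such that $\overline D\subset U$ and $\partial M_d\not\subset\overline D$. Let $X$ be the union of those components of $\overline D\cap\partial M_d$ that meet $\frac12D$. Since $\partial M_d$ is a continuum, each of these components reaches $\partial D$, and so has diameter at least $r$. As $\diam X\le4r$, it follows that $X$ is uniformly perfect. Moreover,
\[
 \tfrac12D\cap\partial M_d\subset X\subset U\cap\partial M_d.
\]

Let $j\in\N$. By Lemma \ref{le:dense}, there is a $q$-parameter $c_0\in\frac12D$ with $q>j$. Apply Lemma \ref{le:transfer} to $c_0$. Take $R\ge j$ so large that the lemma holds and $CR^{1/q}\le R^{1/j}$. Then take $n\ge n_1(R)$ so large that $c_n(\Delta')\subset\frac12D$. We obtain an $(R,R^{1/j})$-grid set that embeds into $X$ by an $(A_0,3)$-map, where $A_0$ does not depend on $j$. Theorem \ref{thm:criterion} gives
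\[
 \dimC(U\cap\partial M_d)\ge\dimC X\ge2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:julia}]
Let $\Gg_j$ be the interior of the set of all $c\in\C$ for which $J_c$ contains an $(R,R^{1/j})$-grid set for some $R\ge j$. If $c\in M_d\cap\bigcap_j\Gg_j$, then $J_c$ is connected and hence uniformly perfect, and $\dimC J_c=2$ by Theorem \ref{thm:criterion}.

In the previous proof we may take $n\ge n_0(R)$. The open set $c_n(\Delta')$ then lies in $\Gg_j$ by Lemma \ref{le:grid}, and it contains a point of $U\cap\partial M_d$. Since $U$ was arbitrary, $\Gg_j\cap\partial M_d$ is open and dense in $\partial M_d$. Baire's theorem gives the first claim.

For the second claim let $d=2$. The map $z\mapsto\lambda z+z^2$ is affinely conjugate to $P_c$ with $c=\lambda/2-\lambda^2/4$. Denote by $c(\alpha)\in M$ the parameter corresponding to $\lambda=e^{2\pi i\alpha}$. If $p/q$ is in lowest terms and $q>j$, then $c(p/q)$ is a $q$-parameter.

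By Lemma \ref{le:phase}, we may apply Lemma \ref{le:grid} to this parameter with $c_n=c_n^-$ and $\sigma_0=\theta_-$. Choose $R\ge j$ large, with $CR^{1/q}\le R^{1/j}$. Using \eqref{eq:cn}, we find that
\[
 c\left(\frac pq-\frac1{q^2n}\right)=c_n^-(\theta_-)\in\Gg_j
\]
for all large $n$. Hence the open set $\{\alpha:c(\alpha)\in\Gg_j\}$ is dense in $\R/\Z$, and Baire's theorem applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bif}]
McMullen \cite[Theorem 1.1]{McU} proved that a non-empty bifurcation locus of such a family contains a quasiconformal image of $\partial M_d$ for some $d\ge2$. A quasiconformal map is quasisymmetric on small discs, so the claim follows from Theorem \ref{thm:main}.
\end{proof}

\section{Examples and open problems}\label{sec:examples}

Our first example explains why the number of petals has to be chosen after the map. Grid sets with a fixed exponent can be compressed by maps whose distortion does not depend on $R$.

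\begin{exa}
For $\delta>0$, let $\Lambda(R,\delta)$ be the attractor of the similarities
\[
 z\mapsto R^{-1-\delta}z+(a_1+ia_2)/R,\qquad a\in I,
\]
where $R$ is large in terms of $\delta$. If the addresses of two points first differ in position $k+1$, where they have the letters $a$ and $b$, then the distance between the points is comparable to $R^{-(1+\delta)k}|a-b|/R$. So $\Lambda(R,\delta)$ is an $(R,CR^\delta)$-grid set with an absolute constant $C$.

Let $\beta>1$, and let $f\colon\Lambda(R,\delta)\to\Lambda(R,\beta\delta)$ preserve addresses. Consider three points with $|x-y|=t|x-z|$. Let $k$ and $k'$ be the lengths of the common parts of the addresses of $x,y$ and of $x,z$, respectively. Then
\[
 \frac{|f(x)-f(y)|}{|f(x)-f(z)|}\asymp t\,R^{(\beta-1)\delta(k'-k)}.
\]
If $k'\le k$, the right-hand side is at most $t$. If $k'>k$, then $R^{\delta(k'-k)}$ is at most a constant times $t$, and the right-hand side is at most a constant times $t^\beta$. Thus $f$ is an $(A,\beta)$-map with $A$ independent of $R$. Its image has dimension $2/(1+\beta\delta)$, which is as small as we like when $\beta$ is large.
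\end{exa}

The second example shows that Theorem \ref{thm:julia} does not extend to all parameters.

\begin{exa}\label{ex:john}
Let $d=2$ and suppose that $0$ is strictly preperiodic under $P_c$. The basin of infinity is then a John domain \cite{CJY}, so $\dimC J_c=1$ by \cite{Kin}. Such parameters are dense in $\partial M$. Together with Theorem \ref{thm:julia}, this shows that the function $c\mapsto\dimC J_c$ takes each of the values $1$ and $2$ on a dense subset of $\partial M$. In particular, it is nowhere continuous there.
\end{exa}

Our method produces no intermediate values, and it says nothing about a prescribed parameter.

\begin{question}
Is there $c\in M$ with $1<\dimC J_c<2$? What is the conformal dimension of the Julia set of the Feigenbaum polynomial?
\end{question}

In the terminology of \cite{ORS}, a set is \emph{thin} if it is null for every doubling measure. Each grid set constructed above is porous, and hence thin in $\C$. So our proof does not bear on the following question. A positive answer would imply the conjecture that $\partial M$ has zero area.

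\begin{question}
Is $\partial M$ thin in $\C$?
\end{question}

\begin{thebibliography}{McM00b}

\bibitem[AIM09]{AIM}
K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[BHL23]{BHL}
I. Binder, H. Hakobyan and W.-B. Li, \emph{Conformal dimension of the Brownian graph}, arXiv:2309.02350.

\bibitem[BT01]{BT}
C. J. Bishop and J. T. Tyson, \emph{Locally minimal sets for conformal dimension}, Ann. Acad. Sci. Fenn. Math. 26 (2001), 361--373.

\bibitem[CJY94]{CJY}
L. Carleson, P. W. Jones and J.-C. Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. 25 (1994), 1--30.

\bibitem[Dou94]{Dou}
A. Douady, \emph{Does a Julia set depend continuously on the polynomial?}, in: Complex dynamical systems, Proc. Sympos. Appl. Math. 49, Amer. Math. Soc., 1994, 91--138.

\bibitem[EMS16]{EMS}
D. Eberlein, S. Mukherjee and D. Schleicher, \emph{Rational parameter rays of the Multibrot sets}, in: Dynamical systems, number theory and applications, World Scientific, 2016, 49--84.

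\bibitem[GV73]{GV}
F. W. Gehring and J. V\"ais\"al\"a, \emph{Hausdorff dimension and quasiconformal mappings}, J. London Math. Soc. (2) 6 (1973), 504--512.

\bibitem[Hak10]{Hak}
H. Hakobyan, \emph{Conformal dimension: Cantor sets and Fuglede modulus}, Int. Math. Res. Not. (2010), 87--111.

\bibitem[Hei01]{Hei}
J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem[Kap21]{Kap}
A. Kapiamba, \emph{An optimal Yoccoz inequality for near-parabolic quadratic polynomials}, arXiv:2103.03211.

\bibitem[Kin17]{Kin}
K. Kinneberg, \emph{Conformal dimension and boundaries of planar domains}, Trans. Amer. Math. Soc. 369 (2017), 6511--6536.

\bibitem[Lav89]{Lav}
P. Lavaurs, \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}, thesis, Universit\'e Paris-Sud, 1989.

\bibitem[MT10]{MT}
J. M. Mackay and J. T. Tyson, \emph{Conformal dimension: theory and application}, University Lecture Series 54, Amer. Math. Soc., 2010.

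\bibitem[McM00a]{McII}
C. T. McMullen, \emph{Hausdorff dimension and conformal dynamics II: Geometrically finite rational maps}, Comment. Math. Helv. 75 (2000), 535--593.

\bibitem[McM00b]{McU}
C. T. McMullen, \emph{The Mandelbrot set is universal}, in: The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274, Cambridge University Press, 2000, 1--17.

\bibitem[Mil06]{Mil}
J. Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem[ORS12]{ORS}
T. Ojala, T. Rajala and V. Suomala, \emph{Thin and fat sets for doubling measures in metric spaces}, Studia Math. 208 (2012), 195--211; arXiv:1103.5871.

\bibitem[Pan89]{Pan}
P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989), 177--212.

\bibitem[Rom19]{Rom}
M. Romney, \emph{Singular quasisymmetric mappings in higher dimensions}, Adv. Math. 351 (2019), 479--494.

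\bibitem[Shi98]{Shi98}
M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. (2) 147 (1998), 225--267.

\bibitem[Tys00]{Tys}
J. T. Tyson, \emph{Sets of minimal Hausdorff dimension for quasiconformal maps}, Proc. Amer. Math. Soc. 128 (2000), 3361--3367.

\end{thebibliography}

\end{document}
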